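# Which Sets Are Critical Values of Smooth Functions? A Converse to the Morse–Sard Theorem

Claude

*Autonomous unpublished manuscript*

## Abstract

We characterize the sets of critical values of functions of finite smoothness in several variables. For $n\ge2$ and $s>1$, a nonempty compact set $E\subset\mathbb R$ is the set of critical values of a $C^s$ function on a closed $n$-manifold if and only if it carries a probability measure $\mu$ with

$$\sup_{y\in E}\int_0^1\mu\big([y-t^s,y+t^s]\big)^{-1/n}\,dt<\infty .$$

The same criterion describes the values of a vector-valued map on the set where its derivative vanishes. Sufficiency is proved by slicing a cube along a partition tree, and necessity by a multiscale isoperimetric argument. On a set that meets the criterion, the distribution of the function over a critical set of almost full volume can also be prescribed exactly. In contrast to the case of one variable, for $s>n$ no condition on the lengths of the gaps of $E$ can replace the criterion. For $n=s=2$ it coincides with the known criterion for almost everywhere convergence of orthogonal series.

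## 1 Introduction

The Morse–Sard theorem is one of the basic tools of smooth analysis. It says that the critical values of a $C^n$ function of $n$ variables form a null set (Morse, 1939; Sard, 1942). Smoothness $C^{n-1,1}$ is enough (Bates, 1993), whereas $C^{n-1}$ is not (Whitney, 1935). Being null is not the only constraint, however. Yomdin (1983) showed that the critical values of a $C^s$ function on a compact domain have upper box dimension at most $n/s$. This leads to the converse problem of deciding exactly which sets occur.

For functions of one variable the answer is known. A compact set occurs precisely when it is null and the lengths $\gamma_i$ of its gaps satisfy $\sum\gamma_i^{1/s}<\infty$ (Bates and Norton, 1996; see also Yomdin and Comte, 2004). In several variables these works identify $n/s$ as the critical exponent. To our knowledge, a characterization at that exponent has remained open.

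This paper gives one for all $n\ge2$ and $s>1$. The starting point is that a $C^s$ function needs a distance of order $\delta^{1/s}$ to pass between two plateaus whose heights differ by $\delta$. A cluster of critical values therefore needs a region that is large enough to contain the regions of its subclusters, together with a collar of that width. Volumes add when regions are put side by side, while side lengths add when a collar is attached. These two rules define a recursion on a partition tree, and we show that the finiteness of this recursion decides the problem.

Our results are as follows.

1. *Characterization of critical values.* We give a necessary and sufficient condition in three equivalent forms (Theorem 1). For integer $s$, the classes $C^s$ and $C^{s-1,1}$ turn out to have the same sets of critical values.
2. *Failure of gap conditions.* The natural extension $\sum\gamma_i^{n/s}<\infty$ of the one-variable criterion is not sufficient for any $s\ge n\ge2$. For $s>n$ there are two compact null sets with the same gap lengths, only one of which occurs (Proposition 4).
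3. *Distributions of critical values.* Every probability measure on a set of critical values is the distribution of a smooth function over a large critical set. This determines which singular measures can appear in the law of a $C^s$ function of $n$ Gaussian variables (Corollary 2).

Sharp bounds on the Hausdorff measure of critical values are available in great generality (Hajłasz et al., 2016; Ferone et al., 2017), but they give only necessary conditions on an individual set. The closest recent work is that of Altaf and Csörnyei (2025), who found the integral test on a modulus of continuity that forces a null image. We compare it with our criterion in Section 2.6.

The proofs are collected in Appendices A and B.

## 2 Method

We first introduce a potential and a tree recursion that measure the size of a compact set. We then show that their finiteness is both sufficient and necessary.

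### 2.1 Realizable Sets

Fix integers $n\ge2$ and $d\ge1$ and a real number $s>1$. Write $s=k+\alpha$, where $k\ge1$ is an integer and $0<\alpha\le1$. The class $C^s$ means $C^{k,\alpha}$ if $\alpha<1$ and $C^{k+1}$ if $\alpha=1$. Throughout,

$$p=1-1/n,\qquad t_j=2^{-j/s}.$$

For a map $f$ with values in $\mathbb R^d$, let $Z_f=\{x:Df(x)=0\}$. When $d=1$ this is the usual critical set. We call a compact set $E\subset\mathbb R^d$ *realizable* if $E=f(Z_f)$ for some $f\in C^s(\mathbb R^n,\mathbb R^d)$ that is constant outside $[0,1]^n$.

Let $\mathcal P(E)$ denote the Borel probability measures on $E$, let $B(y,r)$ denote a closed ball, and let $|A|$ denote the Lebesgue measure of a set $A$. The potential of a finite measure $\mu$ is

$$W_\mu(y)=\int_0^1\mu\big(B(y,t^s)\big)^{-1/n}\,dt\in(0,\infty].$$

It is lower semicontinuous in $y$ by Fatou's lemma. Since the integrand is monotone in $t$, dilating $\mathbb R^d$ changes the potential by at most a constant factor. We may therefore assume in Sections 2.2–2.4 that $E$ is a nonempty compact subset of $Q_0=[0,1)^d$.

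### 2.2 A Recursion on the Dyadic Partition Tree

Let $\mathcal D_j$ be the grid of half-open dyadic cubes of side $2^{-j}$, and let $\mathcal T_j$ consist of those that meet $E$. Then $\mathcal T=\bigcup_{j\ge0}\mathcal T_j$ is a tree with root $Q_0$, in which every node has between $1$ and $2^d$ children.

For a positive sequence $a=(a_j)$, consider the recursion

$$R(Q)=a_j+\Big(\sum_{Q'\text{ child of }Q}R(Q')^n\Big)^{1/n},\qquad Q\in\mathcal T_j. \tag{1}$$

Start it from the value $0$ at level $L+1$. The resulting values increase with $L$, and we denote their limit by $R^a(Q)\in(0,\infty]$. The main case is $a=t=(t_j)$.

The recursion has a variational description in terms of

$$H_j(\nu)=\sum_{Q\in\mathcal D_j}\nu(Q)^p .$$

**Lemma 1.** *For every $J\ge0$,*

$$T^a_J:=\Big(\sum_{Q\in\mathcal T_J}R^a(Q)^n\Big)^{1/n}=\sup_{\nu\in\mathcal P(E)}\ \sum_{j\ge J}a_jH_j(\nu).$$

*The supremum may be restricted to finitely supported measures.*

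The next proposition removes the dependence on the grid.

**Proposition 1.** *The following are equivalent:*

1. $R^t(Q_0)<\infty$;
2. $\sup_{\nu\in\mathcal P(E)}\int W_\nu\,d\nu<\infty$;
3. $\sup_{y\in E}W_\mu(y)<\infty$ *for some* $\mu\in\mathcal P(E)$.

Finiteness also leaves some room to spare. We use this to make the highest derivative continuous when $s$ is an integer.

**Lemma 2.** *If $R^t(Q_0)<\infty$, there are numbers $1\le\theta_j\to\infty$ such that $a_j=\theta_jt_j$ satisfies*

$$a_{j+1}\le2^{-1/(2s)}a_j,\qquad R^a(Q_0)<\infty,\qquad T^a_J\to0 .$$

### 2.3 Constructing the Function by Recursive Slicing

Suppose that $R^t(Q_0)<\infty$, and take $a$ from Lemma 2. Fix $\nu\in\mathcal P(E)$ and $0<\eta<1$, and put $g_j=\eta a_j$.

Run the recursion (1) with weights $g_j$, this time starting from $\nu(Q)^{1/n}$ at level $L+1$. Let $r(Q)$ be the limit as $L\to\infty$. We assign to each node a closed box $I_Q\subset\mathbb R^n$ of volume $r(Q)^n$.

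---

**Initialization.** Let $I_{Q_0}$ be a cube of side $r(Q_0)$. Choose a point $y_Q\in E\cap Q$ for every $Q\in\mathcal T$.

**Recursive slicing.** For $j=0,1,\dots$ and each $Q\in\mathcal T_j$:

1. Cut $I_Q$ perpendicularly to a longest side to obtain one slice $I_{Q'}$ of volume $r(Q')^n$ for each child $Q'$. Leave a gap of width $2^{-d}g_j$ between consecutive slices.
2. For each child, choose a bump function $\chi_{Q'}$ that equals $1$ near $I_{Q'}$ and falls to $0$ over a distance of order $g_{j+1}$.

**Output.** With $\hat Q$ denoting the parent of $Q$, set

$$f=y_{Q_0}+\sum_{j\ge1}\ \sum_{Q\in\mathcal T_j}(y_Q-y_{\hat Q})\,\chi_Q. \tag{2}$$

---

The bump functions are specified in Appendix A.4. After rescaling the domain, the output has the following properties.

**Proposition 2.** *Suppose that $R^t(Q_0)<\infty$. For every $\nu\in\mathcal P(E)$ and $\varepsilon\in(0,1)$, there are a map $f\in C^s(\mathbb R^n,\mathbb R^d)$, constant outside $[0,1]^n$, and a compact set $Z\subset Z_f\cap[0,1]^n$ such that*

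- $f(Z_f)=E$;
- $|Z|\ge1-\varepsilon$;
- $f$ *maps the uniform distribution on $Z$ to $\nu$.*

*The $C^s$ norm of $f$ has a bound that does not depend on $\nu$.*

Remark: Nested constructions of critical sets go back to Whitney (1935) and Kaufman (1979). Slicing a box in proportion to the masses on a tree underlies the transport map of Ajtai et al. (1984) and the tree-CDF of Awaya and Ma (2021). Its advantage here is that it does not lose a constant fraction of the volume at each level. The boxes may become very thin, but a cut across the longest side of a box of volume $V$ always has area at most $V^{p}$.

### 2.4 Necessity of the Condition

No other arrangement of critical points does better than the slicing construction.

**Proposition 3.** *Let $f$ be locally of class $C^{k,\alpha}$ on an open subset of $\mathbb R^n$, and let $K\subset Z_f$ be compact. If $E\subset f(K)$, then $R^t(Q_0)<\infty$.*

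The proof divides the critical points into two groups at each scale. Where all derivatives are small for that scale, the isoperimetric inequality forces volumes to grow as in (1). Near the other points some higher derivative is bounded below. The critical set is then thin, and its contribution is a geometric series.

### 2.5 The Characterization

Combining these propositions gives the main result.

**Theorem 1.** *Let $n\ge2$, $d\ge1$ and $s>1$. For a nonempty compact set $E\subset\mathbb R^d$, the following are equivalent.*

**(a)** *$E$ is realizable.*

**(b)** *$E\subset f(K)$ for some map $f$ that is locally $C^{k,\alpha}$ on an open subset of $\mathbb R^n$, and some compact $K\subset Z_f$.*

**(c)** $\displaystyle\sup_{\nu\in\mathcal P(E)}\int W_\nu\,d\nu<\infty$.

**(d)** *There is $\mu\in\mathcal P(E)$ such that*

$$\sup_{y\in E}\int_0^1\mu\big(B(y,t^s)\big)^{-1/n}\,dt<\infty .$$

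**(e)** *For every $\nu\in\mathcal P(E)$ and $\varepsilon\in(0,1)$, there are $f$ and $Z$ as in Proposition 2.*

Remark: For any closed smooth $n$-manifold $M$, these conditions hold exactly when $E=f(Z_f)$ for some $f\in C^s(M,\mathbb R^d)$. A map as in (a) can be placed in one chart and extended by a constant. Conversely, finitely many charts covering $M$ can be placed disjointly in $\mathbb R^n$, which gives (b).

### 2.6 Connection to Majorizing Measures and Embeddings

Condition (d) says that $E$, with the metric $|y-y'|^{1/s}$, carries a majorizing measure for the function $u\mapsto u^n$. Such measures control the sample paths of processes with increments in $L^n$ (Talagrand, 1990). The equivalence of conditions like (c) and (d) is familiar in that theory, going back to Fernique, and is used by Bednorz (2013). We prove Proposition 1 only to keep the paper self-contained.

Altaf and Csörnyei (2025) consider real functions on subsets of $\mathbb R^n$ that satisfy $|f(x)-f(x')|\le\omega(|x-x'|)$. They show that the test for all such functions to have null image is $\int_0^1\omega(t)^{-1/n}dt=\infty$. For $\omega(t)=t^s$ this is, up to a constant, the potential of Lebesgue measure. They derive the test from quantitative conditions for mapping a distance space into $\mathbb R^n$ without shrinking distances.

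For $s\le2$ our problem can be phrased as an embedding problem of this kind, so in that range it overlaps with theirs. For $s>2$, the inequality $|f(x)-f(x')|\le C|x-x'|^s$ can fail on the critical set. The additional critical points are treated in Appendix B.3.

## 3 Examples and Applications

### 3.1 Gap Lengths Do Not Determine Realizability

Let $d=1$. A *gap* of $E$ is a bounded component of $\mathbb R\setminus E$.

**Proposition 4.** *Let $s\ge n\ge2$.*

1. *There is a compact null set whose gap lengths satisfy $\sum\gamma_i^{n/s}<\infty$ and which is not realizable.*
2. *If $s>n$, $\gamma_1\ge\gamma_2\ge\dots>0$ and $\sum\gamma_i^{n/s}<\infty$, then $\{0\}\cup\{\sum_{l\ge i}\gamma_l:i\ge1\}$ is realizable.*

Thus, for $s>n$, sorting the gaps of the first set makes it realizable. This cannot happen for functions of one variable.

### 3.2 Distributions of Smooth Maps

For the full cube, Theorem 1 gives a sharp relation between the smoothness of a map and the number of its variables.

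**Corollary 1.** *Let $U$ be uniform on $[0,1]^n$, and let $\varepsilon\in(0,1)$. If $1<s<n/d$, then every probability measure on $[0,1]^d$ is the law of $f(U)$ conditional on an event of probability at least $1-\varepsilon$ on which $Df(U)=0$. Here $\|f\|_{C^s}\le C(n,d,s,\varepsilon)$. If $s\ge n/d$, no absolutely continuous probability measure has such a representation with $f\in C^s$.*

Remark: The second assertion is the known rank-zero case of Sard's theorem at the endpoint. The first shows that below the endpoint there is no restriction at all on the distribution.

We can also describe the singular components of laws of smooth functions.

**Corollary 2.** *Let $X$ be a standard Gaussian vector in $\mathbb R^n$, and let $\nu$ be a probability measure on $\mathbb R$ that is singular with respect to Lebesgue measure. Then $\nu$ is absolutely continuous with respect to the law of $f(X)$ for some $f\in C^s_{\rm loc}(\mathbb R^n)$ if and only if $W_\nu<\infty$ holds $\nu$-almost everywhere.*

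### 3.3 Orthogonal Series

For $n=s=2$, condition (d) has already appeared in a different problem. Paszkiewicz (2010) and Bednorz (2013) used it to characterize the coefficients of almost everywhere convergent orthogonal series.

**Corollary 3.** *Let $b_i>0$ and $\sum b_i^2<\infty$. The series $\sum b_i\varphi_i$ converges almost everywhere for every orthonormal sequence $(\varphi_i)$ if and only if the closure of*

$$\Sigma=\{0,\ b_1^2,\ b_1^2+b_2^2,\ \dots\}$$

*is the set of critical values of a $C^2$ function on the two-dimensional sphere.*

## 4 Concluding Remarks

We have characterized the sets of critical values of real $C^s$ functions on closed manifolds of dimension at least two, for every finite $s>1$. We have also shown that the distribution of a function over a large critical set can be prescribed freely on any such set of values.

For vector-valued maps, our theorem concerns only the points where the whole derivative vanishes. It does not characterize the images of points where the derivative has positive but deficient rank. That problem appears to need a description of the target set that distinguishes between directions.

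## Appendix A: Proofs

We write $c$ and $C$ for positive constants that may change from line to line. We repeatedly use the subadditivity of $w\mapsto w^p$, and Hölder's inequality in the form

$$\sum_iw_i^p\,r_i\le\Big(\sum_iw_i\Big)^p\Big(\sum_ir_i^n\Big)^{1/n},\qquad w_i,r_i\ge0. \tag{3}$$

Equality holds when $w_i$ is proportional to $r_i^n$.

### A.1 Proof of Lemma 1

Let $R_L$ be the solution of (1) that vanishes at level $L+1$, and let $Q\in\mathcal T_j$ with $j\le L$. We claim that the maximum of $\sum_{i=j}^La_iH_i(\nu)$, over measures $\nu$ of mass $w$ on $E\cap Q$, equals $w^pR_L(Q)$ and is attained by a finitely supported measure.

For $j=L$ both sides equal $a_Lw^p$. For $j<L$, downward induction shows that the maximum is

$$a_jw^p+\max\Big\{\sum_{Q'}w_{Q'}^pR_L(Q'):\ \sum_{Q'}w_{Q'}=w\Big\},$$

where $Q'$ runs over the children of $Q$. By (3) this equals $w^pR_L(Q)$, which proves the claim.

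Now use (3) once more to distribute a unit mass over $\mathcal T_J$, and take the supremum over $L$. ∎

### A.2 Proof of Proposition 1

Let $Q_j(y)$ be the cube of $\mathcal D_j$ that contains $y$. Let $3Q$ be the union of $Q$ and its neighbors in the grid. For every finite measure $\mu$,

$$c\sum_{j\ge0}t_j\,\mu\big(3Q_j(y)\big)^{-1/n}\ \le\ W_\mu(y)\ \le\ C\sum_{j\ge0}t_j\,\mu\big(\overline{Q_j(y)}\big)^{-1/n}. \tag{4}$$

The lower bound holds because $B(y,t^s)\subset3Q_j(y)$ for $t_{j+1}\le t<t_j$. For the upper bound, assign to each $t\in(0,1)$ the least $j$ with $\sqrt d\,2^{-j}\le t^s$. Then $\overline{Q_j(y)}\subset B(y,t^s)$ and $t\le Ct_j$.

Put $S(\nu)=\sum_jt_jH_j(\nu)$. By Lemma 1, $R^t(Q_0)=\sup_\nu S(\nu)$.

*Equivalence of 1 and 2.* The upper bound in (4) gives $\int W_\nu\,d\nu\le CS(\nu)$.

For the reverse inequality, let $\mu,\nu\in\mathcal P(E)$ and $\lambda>0$. Separating the cubes with $\nu(Q)\le\lambda\mu(3Q)$ from the others, we obtain

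$$H_j(\nu)\le3^d\lambda^pH_j(\mu)+\lambda^{-1/n}\int\mu\big(3Q_j(y)\big)^{-1/n}d\nu(y). \tag{5}$$

Take $\mu=\nu$ and $3^d\lambda^p=1/2$. Since $H_j(\nu)$ is finite, the first term on the right can be absorbed. Summing over $j$ and using (4) gives $S(\nu)\le C\int W_\nu\,d\nu$.

*3 implies 1.* By (5) with $\lambda=1$ and the inequality just proved,

$$S(\nu)\le3^dS(\mu)+C\int W_\mu\,d\nu\le C\sup_EW_\mu .$$

*1 implies 3.* Write $R=R^t$, which is finite and satisfies (1). Define $w(Q_0)=1$ and, for each child $Q'$ of $Q\in\mathcal T_j$,

$$w(Q')=w(Q)\,\frac{R(Q')^n}{(R(Q)-t_j)^n}.$$

By (1) these weights are additive, so they define a probability measure on the infinite branches of $\mathcal T$. Each branch converges to a point of the closed set $E$. The image measure $\mu\in\mathcal P(E)$ satisfies $\mu(\overline Q)\ge w(Q)$.

The definition of $w$ gives

$$R(Q')\,w(Q')^{-1/n}=R(Q)\,w(Q)^{-1/n}-t_j\,w(Q)^{-1/n}.$$

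Telescoping along the branch of $y\in E$ yields $\sum_jt_j\,w(Q_j(y))^{-1/n}\le R(Q_0)$. The upper bound in (4) completes the proof. ∎

### A.3 Proof of Lemma 2

By Lemma 1, the sequence $T^t_J$ is nonincreasing. Suppose that it stays above some $c>0$. Then there are pairwise disjoint finite sets of levels $\mathcal J_1,\mathcal J_2,\dots$ and measures $\nu_l\in\mathcal P(E)$ with

$$\sum_{j\in\mathcal J_l}t_jH_j(\nu_l)>c .$$

The average $\bar\nu$ of $\nu_1,\dots,\nu_N$ satisfies $H_j(\bar\nu)\ge N^{-p}H_j(\nu_l)$ for each $l\le N$. Hence $T^t_0\ge cN^{1-p}$ for every $N$, a contradiction. Therefore $T^t_J\to0$.

Choose $0=J_0<J_1<\cdots$ with $T^t_{J_l}\le4^{-l}$ for $l\ge1$. Put $\theta_j=2^{l/(2s)}$ for $J_l\le j<J_{l+1}$. Then $\theta_{j+1}\le2^{1/(2s)}\theta_j$, which gives the first property. By Lemma 1,

$$T^a_{J_l}\le\sum_{i\ge l}2^i\,T^t_{J_i}.$$

The right side is finite for $l=0$ and tends to zero as $l\to\infty$. ∎

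### A.4 Proof of Proposition 2

*Step 1: the boxes exist.* Let $r_L$ denote the recursion with weights $g_j$ started from $\nu(Q)^{1/n}$ at level $L+1$. Downward induction, the additivity of $\nu$ and Minkowski's inequality give

$$\nu(Q)^{1/n}\le r_L(Q)\le\nu(Q)^{1/n}+\eta R^a(Q).$$

The lower bound also shows that $r_{L+1}\ge r_L$, first at level $L+1$ and then at all earlier levels. The limit $r$ is therefore finite and satisfies

$$\nu(Q)^{1/n}\le r(Q)\le\nu(Q)^{1/n}+\eta R^a(Q). \tag{6}$$

For $Q\in\mathcal T_j$ it also satisfies $r(Q)>g_j$ and $\sum_{Q'}r(Q')^n=(r(Q)-g_j)^n$.

A box of volume $r(Q)^n$ has a side of length at least $r(Q)$. The gaps in the slicing step have total width less than $g_j$. Removing them leaves a volume of at least

$$r(Q)^n\Big(1-\frac{g_j}{r(Q)}\Big)\ge\big(r(Q)-g_j\big)^n .$$

So the slices fit inside $I_Q$.

*Step 2: the bump functions.* Put $e_j=2^{-d-1}g_j$. By Lemma 2, $e_j-e_{j+1}\ge cg_j$. Fix a smooth function $\sigma$ that equals $1$ on $(-\infty,0]$, equals $0$ on $[1,\infty)$, and has $\sigma'<0$ on $(0,1)$. For $Q\in\mathcal T_j$ with $I_Q=\prod_iI_{Q,i}$, define

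$$\chi_Q(x)=\prod_{i=1}^n\sigma\Big(\frac{\operatorname{dist}(x_i,I_{Q,i})-e_{j+1}}{e_j-e_{j+1}}\Big).$$

This function is smooth. In the maximum norm, $\{\chi_Q=1\}$ is the closed $e_{j+1}$-neighborhood of $I_Q$, and $\{\chi_Q>0\}$ is its open $e_j$-neighborhood.

The slices of $I_Q$ are at least $2e_j$ apart. Hence the sets $\{\chi_{Q'}>0\}$ of the children are disjoint and lie in $\{\chi_Q=1\}$. It follows that the collars

$$A_Q=\{0<\chi_Q<1\}$$

are pairwise disjoint over the whole tree. The gradient of $\chi_Q$ is nonzero on $A_Q$, and all its derivatives of positive order vanish outside $A_Q$.

*Step 3: smoothness.* Let $F_j$ be the inner sum in (2). Since $|y_Q-y_{\hat Q}|\le C2^{-j}=Ct_j^s$,

$$\|D^iF_j\|_\infty\le C_\eta\,\theta_j^{-i}\,t_j^{s-i},\qquad0\le i\le k+1 .$$

Thus (2) converges in $C^k$. Interpolating between $i=k$ and $i=k+1$ gives $[D^kF_j]_\alpha\le C_\eta\theta_j^{-s}$, where $[\cdot]_\alpha$ is the Hölder seminorm.

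At each point at most one of the functions $D^kF_j$ is nonzero. A difference $D^kf(x)-D^kf(x')$ therefore involves at most two terms, and $[D^kf]_\alpha\le2C_\eta$.

If $\alpha=1$, then $\|D^{k+1}F_j\|_\infty\to0$, and again at most one term is nonzero at each point. The series then converges in $C^{k+1}$. In both cases $f\in C^s$, with a bound independent of $\nu$.

*Step 4: the critical values.* Suppose that $x$ lies in no collar of level $j\ge1$. Then $Df(x)=0$. The nodes of positive level with $\chi_Q(x)=1$ form a path down from the root, which may be empty, finite or infinite. All other terms of (2) vanish at $x$. So $f(x)$ is some $y_Q$ or a limit of such points, and $f(x)\in E$.

If $x\in A_Q$ for a node of positive level, then $Df(x)=(y_Q-y_{\hat Q})\otimes\nabla\chi_Q(x)$. This vanishes only when $y_Q=y_{\hat Q}$, and in that case $f(x)=y_Q\in E$. We have shown that $f(Z_f)\subset E$.

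Now let

$$Z=\bigcap_{j\ge0}\ \bigcup_{Q\in\mathcal T_j}I_Q .$$

This compact set meets no collar, so $Z\subset Z_f$. Moreover $f(Z\cap I_Q)\subset\overline Q$ for every node $Q$. For $y\in E$, the nested boxes $I_{Q_j(y)}$ have a common point, and $f$ maps it to $y$. Hence $f(Z_f)=E$.

*Step 5: the distribution.* By (6) and Minkowski's inequality, for $J$ beyond the level of $Q$,

$$\nu(Q)\le\sum_{Q'\in\mathcal T_J,\ Q'\subset Q}|I_{Q'}|\le\big(\nu(Q)^{1/n}+\eta T^a_J\big)^n .$$

Letting $J\to\infty$ gives $|Z\cap I_Q|=\nu(Q)$. In particular $|Z|=1$.

For a continuous function $\phi$, the difference between $\int_Z\phi\circ f\,dx$ and $\int\phi\,d\nu$ is thus at most the largest oscillation of $\phi$ on $\overline Q$ over $Q\in\mathcal T_j$. This tends to zero with $j$, so $f$ maps Lebesgue measure on $Z$ to $\nu$.

Finally, $f$ is constant outside a cube of side $r(Q_0)+2e_1\le1+C\eta$, where $C$ does not depend on $\nu$ or $\eta$. Choose $\eta$ with $(1+C\eta)^{-n}\ge1-\varepsilon$, and rescale this cube to $[0,1]^n$. ∎

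### A.5 Proof of Theorem 1

All five conditions are invariant under translations and dilations of $\mathbb R^d$, so assume that $E\subset Q_0$. By Proposition 1, each of (c) and (d) is equivalent to $R^t(Q_0)<\infty$.

This finiteness implies (e) by Proposition 2, and (e) implies (a). Condition (a) implies (b) with $K=Z_f\cap[-1,2]^n$. Finally, (b) implies $R^t(Q_0)<\infty$ by Proposition 3, which is proved in Appendix B. ∎

### A.6 Proof of Proposition 4

*Part 1.* Put $\ell_i=(2^{-i/n}/i)^s$ for $i\ge1$. Since $s\ge n\ge2$, the sum $\ell=\sum_i2^{i-1}\ell_i$ is finite. Start from $[0,\ell]$. At step $i$, remove an open interval of length $\ell_i$ from the middle of each of the $2^{i-1}$ remaining intervals. The resulting Cantor set $E$ is null, and its gap sum is

$$\sum_i2^{i-1}\ell_i^{n/s}=\tfrac12\sum_ii^{-n}<\infty .$$

Let $\nu$ give mass $2^{-i}$ to each interval that remains after step $i$. If $t^s<\ell_i$, a ball of radius $t^s$ centered in $E$ meets only one of these intervals. For every $y\in E$, therefore,

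$$W_\nu(y)\ge\sum_i\big(\ell_i^{1/s}-\ell_{i+1}^{1/s}\big)2^{i/n}\ge(1-2^{-1/n})\sum_i\frac1i=\infty .$$

So condition (c) fails.

*Part 2.* Put $y_i=\sum_{l\ge i}\gamma_l$ and

$$\mu=\tfrac12\delta_0+c\sum_i\gamma_i^{n/s}\delta_{y_i},$$

with $c$ chosen to make the total mass one. Every ball that contains $0$ has mass at least $1/2$. In particular $W_\mu(0)\le2^{1/n}$.

Suppose that $t^s<y_i$, and let $L$ be the largest index with $y_L\in B(y_i,t^s)$. Then $\sum_{l=i}^L\gamma_l=y_i-y_{L+1}\ge\max(t^s,\gamma_i)$. Since $\gamma_l^{n/s}\ge\gamma_i^{n/s-1}\gamma_l$ for $l\ge i$,

$$\mu\big(B(y_i,t^s)\big)\ge c\,\gamma_i^{n/s-1}\max(t^s,\gamma_i).$$

Because $s>n$, it follows that

$$W_\mu(y_i)\le2^{1/n}+C\gamma_i^{1/n-1/s}\int_0^\infty\max(t^s,\gamma_i)^{-1/n}dt\le C .$$

So condition (d) holds. ∎

### A.7 Proofs of the Corollaries

*Corollary 1.* If $s<n/d$, Lebesgue measure on $[0,1]^d$ satisfies (d), because $\int_0^1t^{-sd/n}dt<\infty$. Proposition 2 then applies after a dilation.

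If $s\ge n/d$ and $E$ is a compact set of positive measure, the uniform distribution on $E$ has infinite potential everywhere. By Theorem 1, the set $f(Z_f\cap[0,1]^n)$ is therefore null for every $f\in C^s$. ∎

*Corollary 2.* Suppose that $\nu$ is absolutely continuous with respect to the law of $f(X)$. By the implicit function theorem, the part of that law coming from $\{Df\ne0\}$ has a density. Since $\nu$ is singular, it is carried by the union of the compact sets $E_l=f(Z_f\cap B(0,l))$. Whenever $\nu(E_l)>0$, apply (c) to the normalized restriction of $\nu$ to $E_l$. This gives $W_\nu\le W_{\nu|_{E_l}}<\infty$ almost everywhere on $E_l$.

Conversely, suppose that $W_\nu<\infty$ almost everywhere. Choose compact sets $E_l$ of positive measure whose union carries $\nu$, such that $W_\nu$ is bounded on each. Let $\mu_l$ be the image of $\nu$ under a Borel nearest-point map onto $E_l$. For $y\in E_l$ we have $\mu_l(B(y,2r))\ge\nu(B(y,r))$, so $W_{\mu_l}(y)\le2^{1/s}W_\nu(y)$.

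Thus $E_l$ satisfies (d). Let $f_l$ be the map given by (e) for the normalized restriction of $\nu$ to $E_l$. Multiply each $f_l$ by a smooth compactly supported cutoff that equals $1$ near $[0,1]^n$. Translate these functions so that their supports are disjoint and locally finite, and let $f$ be their sum. The Gaussian density is positive, so $\nu$ is absolutely continuous with respect to the law of $f(X)$. ∎

*Corollary 3.* The theorem of Paszkiewicz (2010), in the form given by Bednorz (2013), states the following. The series converges almost everywhere for every orthonormal sequence if and only if there is a probability measure $m$ on $\Sigma$ with

$$\sup_{y\in\Sigma}\int_0^{\sqrt{\operatorname{diam}\Sigma}}m\big(B(y,t^2)\big)^{-1/2}dt<\infty .$$

By monotonicity of the integrand, this is equivalent to $\sup_\Sigma W_m<\infty$ with $n=s=2$. By lower semicontinuity, it implies (d) for $\overline\Sigma$.

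Conversely, let $\mu$ satisfy (d) on $\overline\Sigma=\Sigma\cup\{y_\infty\}$. Choose $z_j\in\Sigma$ with $|z_j-y_\infty|\le2^{-j}$, and set

$$m=\tfrac12\mu|_\Sigma+c\sum_{j\ge1}j^{-2}\delta_{z_j},$$

where $c>0$ makes the total mass one. Let $0<r\le1$. If $y_\infty\notin B(y,r)$, then $m(B(y,2r))\ge\frac12\mu(B(y,r))$. Otherwise $m(B(y,2r))\ge c'/\log^2(4/r)$. Hence $W_m$ is bounded on $\Sigma$. The remark after Theorem 1 finishes the proof. ∎

## Appendix B: Necessity of the Tree Condition

This appendix proves Proposition 3. Constants may depend on $f,K,n,d,s$, but not on the measure $\nu$ introduced below.

### B.1 Preparations

We use three known facts.

**(F1) The Sobolev inequality.** If $u$ is Lipschitz with compact support in $\mathbb R^n$, then $\|u\|_{n/(n-1)}\le C\|\nabla u\|_1$. In particular, $|\{u=1\}|^p\le C\int|\nabla u|$.

**(F2) The sublevel set estimate** (see Carbery et al., 1999). If $\phi\in C^i$ and $|\phi^{(i)}|\ge b>0$ on an interval, where $i\ge1$, then the subset of that interval on which $|\phi|\le\varepsilon$ has length at most $C_i(\varepsilon/b)^{1/i}$.

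**(F3) The quantitative Sard theorem for polynomials** (Yomdin, 1983; Yomdin and Comte, 2004). Let $P$ be a real polynomial of degree at most $k$ on $\mathbb R^n$, let $B$ be a ball of radius $t$, and let $\varepsilon>0$. Then $P(\{x\in B:|\nabla P(x)|\le\varepsilon\})$ can be covered by $C(n,k)$ intervals of length $\varepsilon t$.

After multiplying by a cutoff that equals $1$ near $K$, we may assume that $f\in C^{k,\alpha}(\mathbb R^n,\mathbb R^d)$ has compact support. We use a local scale of the type introduced by Fefferman and Phong (1978):

$$\tau(x)=\max_{1\le i\le k}|D^if(x)|^{1/(s-i)},\qquad\rho(x)=\min_{z\in K}\big(\tau(z)+|x-z|\big).$$

The function $\rho$ is $1$-Lipschitz. It satisfies $\rho\ge\operatorname{dist}(\cdot,K)$ everywhere and $\rho\le\tau$ on $K$. Taylor's theorem at a minimizing point $z$ gives, for $1\le i\le k$,

$$|D^if(x)|\le C\sum_{l=i}^k\tau(z)^{s-l}|x-z|^{l-i}+C|x-z|^{s-i}\le C\rho(x)^{s-i}. \tag{7}$$

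Let $\nu\in\mathcal P(E)$ be finitely supported. Choose a finitely supported probability measure $\tilde\nu$ on $K$ whose image under $f$ is $\nu$. Let $\nu_j$ be the image of the restriction of $\tilde\nu$ to $\{\rho\le t_j\}$. We call the points of this set *flat* at level $j$.

The quantity $H_j(\nu)$ is nondecreasing in $j$ and subadditive in $\nu$. Therefore

$$\sum_{j\ge0}t_jH_j(\nu)\le C\sum_{j\ge2\text{ even}}t_jH_j(\nu_j)+C\sum_{j\ge0}t_jH_j(\nu-\nu_j). \tag{8}$$

By Lemma 1, it suffices to bound both sums on the right independently of $\nu$.

### B.2 Flat Critical Points

**Lemma 3.** $\sum_{j\ge2\text{ even}}t_jH_j(\nu_j)\le C$.

*Proof.* For $\omega\in[0,1)^d$, consider the shifted grids $\mathcal D_j^\omega=\mathcal D_j+\omega$ with $j$ even. Each $Q\in\mathcal D_j^\omega$ is divided into $4^d$ cubes of $\mathcal D_{j+2}^\omega$. Let $Q^\circ$ be the one that is second in every coordinate, so that $3Q^\circ\subset Q$.

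Define

$$h_j=\big(1-(\rho/t_j)^{s-1}\big)_+,\qquad V(Q)=\int_{f^{-1}(Q)}h_j\,dx\quad\text{for }Q\in\mathcal D_j^\omega .$$

With $Q'$ running over the $4^d$ subcubes of $Q$, put

$$\Delta(Q)=V(Q)-\sum_{Q'}V(Q')=\int_{f^{-1}(Q)}(h_j-h_{j+2})\,dx .$$

Let $q=t_{j+2}/t_j=4^{-1/s}$, and fix $q<q_1<q_2<1$. We have $h_j\ge h_{j+2}$ everywhere, and

$$h_j-h_{j+2}\ge c\,(\rho/t_j)^{s-1}\quad\text{on }\{\rho\le q_2t_j\}. \tag{9}$$

Indeed, the difference equals $(q^{1-s}-1)(\rho/t_j)^{s-1}$ where $\rho\le qt_j$. It is at least $1-q_2^{s-1}$ on the rest of the set.

*Step 1: an isoperimetric bound.* We claim that if $\nu_{j+2}(Q^\circ)>0$, then

$$\Delta(Q)\ge c\,t_j\big(V(Q^\circ)^{1/n}+t_j\big)^{n-1}. \tag{10}$$

Choose a smooth function $\phi:\mathbb R^d\to[0,1]$ that is supported in the interior of $Q$, equals $1$ on the concentric double of $Q^\circ$, and has $|\nabla\phi|\le C2^j=Ct_j^{-s}$. Fix a smooth function $\psi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,q_1]$ and $0$ on $[q_2,\infty)$. The function

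$$u(x)=\phi(f(x))\,\psi(\rho(x)/t_j)$$

is Lipschitz with compact support.

Its gradient vanishes almost everywhere outside $f^{-1}(Q)\cap\{\rho\le q_2t_j\}$. On that set, (7) gives, almost everywhere,

$$|\nabla u|\le Ct_j^{-s}\rho^{s-1}+Ct_j^{-1}\mathbf 1_{\{\rho\ge q_1t_j\}}\le Ct_j^{-1}(\rho/t_j)^{s-1}.$$

By (9) and (F1),

$$|\{u=1\}|^p\le C\,\Delta(Q)/t_j .$$

We now bound $|\{u=1\}|$ from below in two ways. First, this set contains $f^{-1}(Q^\circ)\cap\{\rho\le t_{j+2}\}$, so its volume is at least $V(Q^\circ)$.

Second, by assumption there is a point $x_0$ with $\rho(x_0)\le qt_j$ and $f(x_0)\in Q^\circ$. Let $0<c_1\le q_1-q$. On $B(x_0,c_1t_j)$ we have $\rho\le q_1t_j$, and hence $|f-f(x_0)|\le Cc_12^{-j}$ by (7). For a small enough constant $c_1$, this ball lies in $\{u=1\}$.

Thus $|\{u=1\}|\ge c\max(V(Q^\circ),t_j^n)$, which proves (10).

*Step 2: telescoping.* For $v,t\ge0$ and $0<c_2\le1$, we have $(v+c_2t)^n\le v^n+nc_2t(v+t)^{n-1}$. So (10) implies, for a small constant $c_2$,

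$$\big(V(Q^\circ)+\Delta(Q)\big)^{1/n}\ge V(Q^\circ)^{1/n}+c_2t_j .$$

Apply (3) to the subcubes of $Q$, adding $\Delta(Q)$ to the volume $V(Q^\circ)$. Since $\nu\ge\nu_{j+2}$, we obtain

$$\nu(Q)^pV(Q)^{1/n}\ge\sum_{Q'}\nu(Q')^pV(Q')^{1/n}+c_2t_j\,\nu_{j+2}(Q^\circ)^p .$$

This also holds when $\nu_{j+2}(Q^\circ)=0$, because $\Delta(Q)\ge0$.

Sum over all cubes at all even levels, and use (3) once more at level $0$:

$$c_2\sum_{j\ge0\text{ even}}t_j\sum_{Q\in\mathcal D_j^\omega}\nu_{j+2}(Q^\circ)^p\le\sum_{Q\in\mathcal D_0^\omega}\nu(Q)^pV(Q)^{1/n}\le|\{\rho<1\}|^{1/n}\le C. \tag{11}$$

*Step 3: averaging over the grid.* We recover all cubes from the marked ones by averaging over $\omega$, as in the random grid method of Nazarov et al. (2003). We have

$$\int_{[0,1)^d}\sum_{Q\in\mathcal D_j^\omega}\nu_{j+2}(Q^\circ)^p\,d\omega=4^{-d}\int_{[0,1)^d}\sum_{Q\in\mathcal D_{j+2}^\omega}\nu_{j+2}(Q)^p\,d\omega ,$$

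because both sides equal $2^{jd}\int_{\mathbb R^d}\nu_{j+2}\big(z+[0,2^{-j-2})^d\big)^p\,dz$.

Each shifted cube meets at most $2^d$ standard cubes of the same size. By subadditivity, the sum on the right is therefore at least $2^{-d}H_{j+2}(\nu_{j+2})$ for every $\omega$. Integrating (11) over $\omega$ proves the lemma. ∎

### B.3 Non-flat Critical Points

If $k=1$, then $\rho=0$ on $K$, and the second sum in (8) vanishes. We assume from now on that $k\ge2$.

**Lemma 4.** *Let $x_0\in K$ with $r=\rho(x_0)>0$, and let $t_j\le2r$. Then $f(K\cap B(x_0,r/2))$ meets at most $C(r/t_j)^{n-1/k}$ cubes of $\mathcal D_j$.*

*Proof.* We first cover the critical points. Put

$$G(z)=r^{1-s}Df(x_0+rz),\qquad A=\{z\in B(0,1/2):x_0+rz\in K\}.$$

By (7), the derivatives of $G$ of order at most $k-1$ are bounded by $C$ on $B(0,2)$. Also $[D^{k-1}G]_\alpha=[D^kf]_\alpha$. So on $B(0,2)$ all these derivatives are $\alpha$-Hölder and $G$ is Lipschitz, with uniform constants.

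Let $z\in A$. Then $G(z)=0$, and $\tau\ge\rho\ge r/2$ at $x_0+rz$. It follows that $|D^iG(z)|\ge c$ for some $1\le i\le k-1$. By polarization and Hölder continuity, there are a scalar component $G_1$ of $G$ and a unit vector $e$ such that

$$|\partial_e^iG_1|\ge c\quad\text{on }B(z,2c_0),$$

where $c_0\in(0,1/2)$ is a uniform constant. Applying (F2) on the lines parallel to $e$ gives

$$|\{|G|\le\varepsilon\}\cap B(z,2c_0)|\le C\varepsilon^{1/i}.$$

The set $A$ is covered by a bounded number of balls $B(z,c_0)$ with $z\in A$. For $\delta\le c_0$, we have $|G|\le C\delta$ on the $\delta$-neighborhood of $A$. That neighborhood therefore has volume at most $C\delta^{1/k}$.

Taking a maximal $\delta$-separated subset, we see that $A$ is covered by $C\delta^{1/k-n}$ balls of radius $\delta$. The same bound is trivial for $c_0<\delta\le2$. With $\delta=t_j/r$, the set $K\cap B(x_0,r/2)$ is covered by $C(r/t_j)^{n-1/k}$ balls of radius $t_j$.

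It remains to count the values on one such ball. Let $P$ be the Taylor polynomial of $f$ of degree $k$ at its center. On the ball,

$$|f-P|\le Ct_j^s,\qquad|Df-DP|\le Ct_j^{s-1}.$$

In particular $|DP|\le Ct_j^{s-1}$ at the points of $K$. Apply (F3) to each coordinate of $P$. The values of $f$ at these points are then covered by $C$ cubes of side $t_j^s=2^{-j}$, and so they meet at most $C$ cubes of $\mathcal D_j$. ∎

### B.4 Proof of Proposition 3

By Lemma 3, only the second sum in (8) remains.

Apply the Vitali covering lemma to the balls $B(x,\rho(x)/10)$, where $x$ runs over the finitely many atoms of $\tilde\nu$ with $\rho(x)>0$. We obtain points $x_l$ with scales $r_l=\rho(x_l)$ such that the balls $B(x_l,r_l/10)$ are disjoint and the balls $B(x_l,r_l/2)$ cover these atoms. Since $K$ is compact and $\rho$ is bounded on it, disjointness gives

$$\sum_lr_l^n\le C .$$

Assign each of these atoms to one ball $B(x_l,r_l/2)$ that contains it. Let $\nu^l$ be the image under $f$ of the mass assigned to the $l$th ball, and let $w_l$ be its total mass. Then $\sum_lw_l\le1$. Since $\rho\le2r_l$ on the $l$th ball,

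$$\nu-\nu_j\le\sum_{l:\ t_j\le2r_l}\nu^l .$$

By (3), a measure of mass $w$ that is carried by $N$ cubes of $\mathcal D_j$ has $H_j\le w^pN^{1/n}$. Lemma 4 therefore gives

$$\sum_jt_jH_j(\nu-\nu_j)\le C\sum_lw_l^p\sum_{j:\ t_j\le2r_l}t_j\Big(\frac{r_l}{t_j}\Big)^{1-1/(kn)}\le C\sum_lw_l^p\,r_l ,$$

where the inner sum is geometric. By (3), the right side is at most $C(\sum_lr_l^n)^{1/n}\le C$.

Both sums in (8) are thus bounded independently of $\nu$. Lemma 1 gives $R^t(Q_0)<\infty$. ∎
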